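\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pn}{\mathbb{P}_n}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}[1]{\|#1\|_{\rm op}}
\newcommand{\fr}[1]{\|#1\|_{\rm F}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\be}{\bar\epsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\title{Polynomial-Time Covariance and Scatter Matrix Estimation\\ under Huber's Contamination Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
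Under Huber's $\epsilon$-contamination model, the minimax rate for a $p\times p$ Gaussian covariance matrix in squared operator norm is $p/n\vee\epsilon^2$. No efficient algorithm is known for the depth estimator that attains it. We construct a polynomial-time estimator with rate $p/n\vee\epsilon^2\vee\epsilon p/\sqrt n$, free of logarithmic factors. This is the minimax rate when $n\epsilon^2\lesssim1$ or $n\epsilon^2\gtrsim p^2$. In between, a matching lower bound for low-degree tests indicates that the third term cannot be avoided. The same estimator attains the minimax rate $p^2/n\vee\epsilon^2$ in squared relative Frobenius norm, where error $O(\epsilon)$ was previously available only in quasi-polynomial time. The operator norm bound extends to bandable matrices and to elliptical distributions.
\end{abstract}

\section{Introduction}

A single outlier can ruin a sample covariance matrix. The classical framework for studying this problem is Huber's model \cite{huber}, in which $X_1,\dots,X_n\in\mathbb{R}^p$ are drawn independently from $(1-\epsilon)N(0,\Sigma)+\epsilon Q$ and $Q$ is arbitrary. Chen, Gao and Ren \cite{cgr} proved that the minimax rate in squared operator norm is $p/n\vee\epsilon^2$. Their estimator maximizes a matrix depth, and they asked whether the rate can be reached in polynomial time. Later statistical work replaced $p$ by the effective rank \cite{mz} and treated general constraint sets \cite{ojn}, without providing efficient algorithms.

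The algorithmic literature, which began with \cite{dkk16,lrv}, leaves two gaps. The first is the dependence on $\epsilon$. Polynomial-time covariance estimators have error $O(\epsilon\log(1/\epsilon))$ \cite{dkk16,liye,novikov}. Diakonikolas et al.\ \cite{dkk18} reached $O(\epsilon)$ with ${\rm poly}(p,1/\epsilon)$ observations, at the cost of a factor $(1/\epsilon)^{O(\log^4(1/\epsilon))}$ in the running time. They posed the removal of this factor as an open problem, and the question is repeated in \cite{liye}. For means and regression, error $O(\epsilon)$ is available in polynomial time \cite{dkk18,dkpp}. The second gap is the sample size. Lower bounds in restricted models suggest that constant error already requires $n\gtrsim p+\epsilon^2p^2$ \cite{dks,maowein,dhpt}. The best algorithm that we know of, by Diakonikolas, Hopkins, Pensia and Tiegel \cite{dhpt}, uses $\epsilon^2p^{2+2\gamma}+p^{1+\gamma}$ observations up to logarithms and runs in time $n^{O(1/\gamma)}$.

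This paper closes both gaps. We give a polynomial-time estimator, which does not need to know $\epsilon$, with squared operator norm error of order
\begin{equation}\label{eq:rate}
\frac pn\vee\epsilon^2\vee\frac{\epsilon p}{\sqrt n}\ \asymp\ \Big(\epsilon+\frac1{\sqrt n}\Big)\Big(\epsilon+\frac p{\sqrt n}\Big).
\end{equation}
The question of \cite{cgr} therefore has a positive answer when $n\epsilon^2\lesssim1$ or $n\epsilon^2\gtrsim p^2$. In the remaining range, we show that polynomials of bounded degree cannot detect a perturbation of the size given by (\ref{eq:rate}). In relative Frobenius norm the estimator is minimax optimal whenever the minimax rate is below a small constant. This resolves the problem of \cite{dkk18} for the covariance, with the optimal sample size $n\asymp p^2/\epsilon^2$.

The estimator has two stages. The first is a filter in the style of \cite{dkk16}, driven by a semidefinite program of fixed degree for which we prove a bound without logarithmic loss. The second learns a weight function from the data and subtracts the effect of that function on the model. It replaces the exhaustive search of \cite{dkk18}.

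Section \ref{sec:pro} introduces the reweighting idea. Section \ref{sec:main} defines the estimator and gives its rates, and Section \ref{sec:ell} treats elliptical distributions. The lower bound is in Section \ref{sec:low}. Section \ref{sec:disc} discusses the scope of the results, and Section \ref{sec:proof} contains the proofs.

We end with notation. We write $P_\Gamma=N(0,\Gamma)$, $Pf=\int f\,dP$ and $\ip{A,B}=\tr(A^TB)$, and $\Pn$ is the empirical distribution. The Euclidean norm is $\|\cdot\|$. For positive definite $A,B$, let $d_{\rm op}(A,B)$ and $d_{\rm F}(A,B)$ be the operator and Frobenius norms of $\log(A^{-1/2}BA^{-1/2})$. Both are metrics \cite[Chapter 6]{bhatia}. When $d_{\rm op}\le1$, they are comparable to the corresponding norms of $A^{-1/2}BA^{-1/2}-I$. The letters $C,c$ denote positive absolute constants that may vary between occurrences. Running time counts operations on real numbers, with eigendecompositions, elementary functions and random draws as primitives.

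\section{Prologue: Reweighting at the Population Level}\label{sec:pro}

Let $T$ be a feature vector with $PTT^T=I$ under the inlier distribution $P$, and let $Q$ have finite support. Fix a large constant $K$, and let $M\succeq0$ maximize
$$Q\big(1-e^{-T^TMT}\big)-K\tr M.$$
Put $w=e^{-T^TMT}$. Comparison with $M=0$ gives $\tr M\le1/K$, so $P(1-w)\le1/K$. The first-order condition gives $Q(wTT^T)\preceq KI$. By Cauchy--Schwarz, the outliers contribute at most $\epsilon\sqrt K$ to the weighted mean of $T$.

The weights may remove a constant fraction of the inliers, which an ordinary filter cannot afford. However, $w$ is a known function, so its effect on the inliers can be computed under the model and subtracted. Corrections of this kind are familiar from weighted model fitting \cite{windham} and truncated statistics \cite{dgtz}. Our task is to learn $w$ when $P$ and $Q$ are both unknown.

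\section{Robust Covariance Matrix Estimation}\label{sec:main}

\subsection{The Estimator}

We first construct an estimator $\hat\Sigma_k$ that tolerates $k$ outliers, for an integer $k\ge\sqrt n$. Set
\begin{equation}\label{eq:par}
\be=\frac kn,\qquad\eta=\be+\frac p{\sqrt n},\qquad r=\sqrt{\be\eta},\qquad t=k(\eta\wedge1),\qquad\tau=C_0\sqrt{\be\Big(1+\frac p{\sqrt n}\Big)}.
\end{equation}
The construction uses large absolute constants $C_0,K,K'$ and a small one $c_*$, chosen in this order. We call $k$ \emph{admissible} if $r\le c_*$. Note that $\be\le r\le\eta$ and $p/n\le r^2$.

Let $\cK_k$ be the cone of block matrices $Z=(Z_{ij})_{0\le i,j\le n}\succeq0$ in which every block is a \emph{symmetric} $p\times p$ matrix and
$$Z_{0i}=Z_{ii}\quad(1\le i\le n),\qquad\sum_{i=1}^nZ_{ii}\preceq kZ_{00}.$$
It contains $(\pi_i\pi_jvv^T)_{ij}$ whenever $\pi_0=1$ and $(\pi_1,\dots,\pi_n)$ is the indicator of a set of at most $k$ indices. It is invariant under applying one congruence to all blocks. Also $0\preceq Z_{ii}\preceq Z_{00}$, since $Z_{00}-Z_{ii}=Z_{00}-2Z_{0i}+Z_{ii}$.

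\begin{thm}\label{thm:cert}
Let $y_1,\dots,y_n$ be i.i.d.\ $N(0,I_p)$, with $p\le n$ and $\sqrt n\le k\le n$. With probability at least $1-e^{-k}$,
$$\frac1n\sum_{i=1}^ny_i^TZ_{ii}y_i\le C\sqrt{\be\Big(1+\frac p{\sqrt n}\Big)}\,\tr Z_{00}\qquad\text{for all }Z\in\cK_k.$$
\end{thm}

This certifies a bound on the sparse singular values of a Gaussian matrix. The bound has the form found in \cite{dhpt}, but it needs neither growing degree nor additional factors of $p^\gamma$ or $\log n$.

\paragraph{Stage 1: filtering.} Start with weights $w_i=1$ and repeat the following. Let $S=n^{-1}\sum_iw_iX_iX_i^T$. Maximize $n^{-1}\sum_iw_ig_i$, where $g_i=X_i^TZ_{ii}X_i$, over $Z\in\cK_k$ with $\ip{Z_{00},S}\le1$, to additive accuracy $\tau$. Stop if the value found is at most $4\tau$. Otherwise multiply each $w_i$ by $1-g_i/\max_{j:w_j>0}g_j$.

If $\eta>1/K'$, set $\hat\Sigma_k=S$. Otherwise continue.

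\paragraph{Stage 2: reweighting.} Multiply the observations by $S^{-1/2}$, and replace by zero those whose squared norm exceeds $n$. Let $\cC=\{\Gamma:I/2\preceq\Gamma\preceq2I\}$ and $T_\Gamma(x)=(xx^T-\Gamma,1)$, viewed as a vector in the Euclidean space of pairs (symmetric matrix, scalar). Start with $\Gamma=I$. Let $\rho$ be the smallest of $K'\eta,2K'\eta,4K'\eta,\dots$ that is at least $\sqrt p$.
\begin{enumerate}
\item Set $\lambda=K\rho(1+\rho)$ and $h=n^{-5}$, and let $s$ be the zero function.
\item While $(\Pn-P_\Gamma)(e^{-s}T_\Gamma T_\Gamma^T)$ has an eigenvalue above $2\lambda$, take a unit eigenvector $a$ for it and add $h\ip{a,T_\Gamma}^2$ to $s$.
\item Put $\Gamma^+=\Gamma+(\Pn-P_\Gamma)\big(e^{-s}(xx^T-\Gamma)\big)$.
\item If $\rho=K'\eta$, return $\hat\Sigma_k=S^{1/2}\Gamma^+S^{1/2}$. Otherwise let $\Gamma$ be the Frobenius projection of $\Gamma^+$ onto $\cC$, halve $\rho$, and go to Step 1.
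\end{enumerate}

Both stages take polynomial time. Each round of Stage 1 sets a weight to zero. After whitening by $S$, its program has bounded coefficients and a fixed bounded feasible set. That set has a relative interior point with inverse polynomial margin, namely $(\E\pi_i\pi_j\,I/(2p))_{ij}$ with $\pi_0=1$ and independent $\pi_i\sim{\rm Bernoulli}(k/(2n))$. So the ellipsoid method applies. In Stage 2, the integrals under $P_\Gamma$ are computed to Frobenius accuracy $\be$ by entrywise median-of-means simulation. Polynomially many draws make all of them accurate with probability $1-e^{-n}$. If $S$ is singular, if Step 2 exceeds $n^5$ iterations, or if the output is not positive definite, we return $I$.

Finally, $k$ is chosen by Lepski's method \cite{lepski} among the admissible values $2^j\lceil\sqrt n\rceil$, $j\ge0$. Let $\hat k$ be the smallest one such that every larger one $l$ satisfies $d_{\rm op}(\hat\Sigma_{\hat k},\hat\Sigma_l)\le2C_*r_l$ and, if $p/\sqrt n\le1/(2K')$, also $d_{\rm F}(\hat\Sigma_{\hat k},\hat\Sigma_l)\le2C_*\eta_l$. Here subscripts indicate the value of $k$ in (\ref{eq:par}), and $C_*$ is the constant of Theorem \ref{thm:master}. The estimator is $\hat\Sigma=\hat\Sigma_{\hat k}$, or $I$ if no value is admissible.

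\subsection{General Covariance Matrix}

For $\delta\in(0,1/2)$, define
$$\cR(p,\delta)=\Big(\frac pn\vee\epsilon^2\Big)+\frac{\log(1/\delta)}n+\frac p{\sqrt n}\Big(\epsilon+\frac{\log(1/\delta)}n\Big).$$
The first two terms form the bound of \cite[Theorem 3.1]{cgr}.

\begin{thm}\label{thm:main}
There are absolute constants $C,c>0$ such that the following holds for all $\Sigma\succ0$ and all $Q$. If $\cR(p,\delta)\le c$, then with probability at least $1-\delta$,
$$\op{\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I}^2\le C\,\cR(p,\delta).$$
If in addition $p^2\le cn$, then on the same event
$$\fr{\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I}^2\le C\Big(\Big(\frac{p^2}n\vee\epsilon^2\Big)+\frac{\log(1/\delta)}n\Big).$$
\end{thm}

When $\log(1/\delta)\le\sqrt n$, the rate $\cR(p,\delta)$ is (\ref{eq:rate}) plus $\log(1/\delta)/n$. When $n\epsilon^2\ge p^2$, it has the order of the depth estimator's bound for every $\delta$. The Frobenius rate is optimal: $p^2/n$ is the classical rate, and $\epsilon^2$ follows from \cite[Theorem 5.1]{cgr}.

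\begin{remark}
Stage 1 also works when an adversary inspects the sample and replaces $\epsilon n$ points, because Lemma \ref{lem:filter} is deterministic. For known $\epsilon\le c$, it gives small constant relative error once $n\ge C(p+\epsilon^2p^2)$. This removes the polynomial and logarithmic losses from the covariance result of \cite{dhpt} in its own model.
\end{remark}

\subsection{Bounded and Bandable Covariance Matrices}

Let $\mathcal F(M)=\{\Sigma:0\preceq\Sigma\preceq MI\}$ for a known $M\ge1$. Over this class no smallness condition is needed.

\begin{corollary}\label{cor:band}
For all $n,p,\epsilon,\delta$, there are polynomial-time estimators with the following guarantees, each holding with probability at least $1-\delta$ for every $Q$.
\begin{enumerate}
\item[(i)] If $\Sigma\in\mathcal F(M)$, then $\op{\hat\Sigma-\Sigma}^2\le CM^2\cR(p,\delta)$.
\item[(ii)] Given an integer $m\geq 1$, if $\Sigma\in\mathcal F(M)$ and $\max_j\sum_{i:|i-j|>m}|\Sigma_{ij}|\le\Delta$, then $\op{\hat\Sigma-\Sigma}^2\le CM^2\cR(2m,\delta/p)+2\Delta^2$.
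\end{enumerate}
\end{corollary}

For bandwidth $m$, fixed $\delta$ and $\log p\le\sqrt n$, the rate in (ii) is $(m+\log p)/n+\epsilon^2+\epsilon m/\sqrt n$. The first two terms are the minimax rate of \cite{cgr}. Bandable matrices correspond to $\Delta=M_0m^{-\alpha}$, and no lower bound on their eigenvalues is required.

\section{Extension to Elliptical Distributions}\label{sec:ell}

Now let the inliers have the form $X=\xi\Sigma^{1/2}U$, where $\Sigma\succ0$, $U$ is uniform on the unit sphere, and $\xi>0$ is independent of $U$. The distribution function $G$ of $(u^TX)^2/u^T\Sigma u$ does not depend on $u$. Following \cite{cgr}, we fix the scale of the scatter matrix $\Sigma$ by $G(1)=1/2$, and assume for some $\kappa>0$ and $\alpha\in(0,1]$ that
\begin{equation}\label{eq:G}
|G(1+z)-1/2|\ge\kappa^{-1/2}|z|\qquad\text{for }|z|<\alpha.
\end{equation}

\begin{thm}\label{thm:ell}
There is a polynomial-time estimator, depending only on the data, with the following property. Assume (\ref{eq:G}), $\cR(p,\delta)\le c$ and $\kappa(\epsilon^2+\log(1/\delta)/n)\le c\alpha^2$. Then for every $Q$, with probability at least $1-\delta$,
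$$\op{\hat\Sigma-\Sigma}^2\le C\op\Sigma^2\Big(\cR(p,\delta)+\kappa\Big(\epsilon^2+\frac{\log(1/\delta)}n\Big)\Big).$$
\end{thm}

Unlike in \cite[Theorem 4.1]{cgr}, the factor $\kappa$ does not multiply $p/n$. The closest efficient result is due to Novikov \cite{novikov}. Under replacement contamination, it estimates $\Sigma$ up to scale with relative error $O(\epsilon\log(1/\epsilon))$, assuming $n\gtrsim p^2\log^5p/\epsilon^2$ and effective rank at least $C\log p$. We borrow from that work the use of spatial signs with successive preconditioning on fresh data.

\section{A Computational Lower Bound}\label{sec:low}

We use the low-degree framework \cite{kwb}. The construction hides one non-Gaussian direction, as in \cite{dks}. Bounds of this type appear in \cite{maowein,dhpt}; the version below makes the dependence on the degree explicit.

Under $\E_0$, the observations are i.i.d.\ $N(0,I)$. Under $\E_1$, a unit vector $v$ is drawn uniformly, and the observations are then i.i.d.\ from
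$$(1-\epsilon)N(0,I-\theta vv^T)+\epsilon N\Big(0,I+\frac{(1-\epsilon)\theta}\epsilon vv^T\Big).$$
Both hypotheses lie in Huber's model, and their covariance parameters are $\theta$ apart. An estimator with error below $\theta/2$ would distinguish them.

\begin{thm}\label{thm:low}
Let $0<\epsilon\le1/2$, $1\le D\le n\epsilon^2$, $\theta>0$ and $\theta^2\le\frac14\wedge\frac{\epsilon p}{32\sqrt{nD}}$. Every polynomial $f$ of degree at most $D$ in the observations satisfies
$$|\E_1f-\E_0f|^2\le\tfrac1{12}{\rm Var}_0(f).$$
\end{thm}

If $D>n\epsilon^2$, then $\epsilon p/\sqrt{nD}<p/n$ and the minimax lower bound is already stronger. Thus (\ref{eq:rate}) is matched up to constants for bounded degree, and up to a factor $\sqrt{\log n}$ for degree $O(\log n)$.

\section{Discussion}\label{sec:disc}

The upper bounds are unconditional. Theorem \ref{thm:low} is evidence of hardness and does not rule out all polynomial-time algorithms; see \cite{jv} for a problem on which the low-degree prediction fails. We do not know whether the rate $p/n\vee\epsilon^2\vee\epsilon p/\sqrt{nD}$ is attainable in time $n^{O(D)}$ for growing $D$.

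An unknown Gaussian mean is handled by passing to $(X_{2i-1}-X_{2i})/\sqrt2$, which at most doubles $\epsilon$. The relative error bounds need $\epsilon$ below a small constant, and beyond it Corollary \ref{cor:band} only uses the boundedness of the class. We have not treated the sparse classes of \cite{cgr}, and we have not tried to reduce the large exponent in the running time.

\section{Proofs of Main Results}\label{sec:proof}

We use symmetrization, contraction, Gaussian concentration and covering arguments in their standard forms \cite{blm,versh}. We also use three specific inequalities. First, an $m\times p$ standard Gaussian matrix $Y$ satisfies, with probability $1-2e^{-u}$,
\begin{equation}\label{eq:wish}
\op{Y^TY-mI}\le C\big(\sqrt{m(p+u)}+p+u\big).
\end{equation}
Second, Talagrand's inequality \cite[Chapter 12]{blm} concerns $V=\sup_f|(\hat P-P)f|$, based on $m$ observations, with $|f|\le b$ and $Pf^2\le\sigma^2$. It gives $V\le2\E V+C(\sigma\sqrt{u/m}+bu/m)$ with probability $1-e^{-u}$. Third, the Maurey--Pisier inequality \cite{pisier} states that $\E\|F(g)-\E F(g)\|\le\frac\pi2\E\|DF(g)g'\|$ for a Lipschitz map $F$ into a finite-dimensional normed space and independent standard Gaussian vectors $g,g'$.

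Throughout, $H(y)=yy^T-I$ and $p'=p+\log n$, and $\varsigma_i$ are independent random signs.

\subsection{Auxiliary Lemmas}

The first lemma adapts the moment comparisons of Haagerup and Thorbj\o rnsen \cite{ht} and Buchholz \cite{buch}.

\begin{lemma}\label{lem:tensor}
Let $b_i$ be symmetric $N\times N$ matrices, with $b_*=\max_i\op{b_i}$ and $\sigma^2=\op{\sum_ib_i^2}$. Let $y_i$ be i.i.d.\ $N(0,I_p)$. For even $m\ge\log(2Np)$,
$$\Big(\E\Big\|\sum_ib_i\otimes H(y_i)\Big\|_{\rm op}^m\Big)^{1/m}\le C\big(\sigma\sqrt{p+m}+b_*(p+m)\big).$$
If all $b_i\succeq0$, then $(\E\op{\sum_ib_i\otimes y_iy_i^T}^m)^{1/m}\le C(\op{\sum_ib_i}+b_*(p+m))$.
\end{lemma}

\begin{proof}
Write $i\sim\Pi$ if $(i_1,\dots,i_m)$ is constant on each block of a partition $\Pi$ of $\{1,\dots,m\}$. Apply Wick's formula and group the pairings by their connected components. This gives $\E\tr(H(y_{i_1})\cdots H(y_{i_m}))=\sum_\Pi c_\Pi\mathbb{I}\{i\sim\Pi\}$, where $\Pi$ ranges over partitions without singletons and $c_\Pi\ge0$ depends only on $\Pi$ and $p$. We claim that
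$$\Big\|\sum_{i\sim\Pi}b_{i_1}\cdots b_{i_m}\Big\|_{\rm op}\le\sigma^{2|\Pi|}b_*^{m-2|\Pi|}.$$
Attach to each block an auxiliary space with orthonormal basis $e_0,e_1,\dots$. At the first, intermediate and last positions of the block, place respectively $\sum_ib_i\otimes e_0e_i^T$, $\sum_ib_i\otimes e_ie_i^T$ and $\sum_ib_i\otimes e_ie_0^T$, acting as the identity on the other auxiliary spaces. These operators have norms $\sigma$, $b_*$ and $\sigma$. Their product is the sum in the claim tensored with a projection, which proves the claim.

With $\ell=\lceil\sigma^2/b_*^2\rceil\le2\sigma^2/b_*^2$, it follows that
$$\E\tr\Big(\sum_ib_i\otimes H(y_i)\Big)^m\le Nb_*^m\sum_\Pi c_\Pi\ell^{|\Pi|}=Nb_*^m\,\E\tr\Big(\sum_{i\le\ell}H(y_i)\Big)^m.$$
Now (\ref{eq:wish}) gives the first bound. The second follows from $\sigma^2\le b_*\op{\sum_ib_i}$.
\end{proof}

The next lemma bounds a thresholded Gram matrix. Related bounds are used for sparse principal components in \cite{dm}.

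\begin{lemma}\label{lem:soft}
Let $x_1,\dots,x_n$ be i.i.d.\ $N(0,I_p)$, let $\mathcal I,\mathcal J$ be disjoint index sets, and let $f(u)={\rm sign}(u)(|u|-\sqrt n)_+$. Then $\E\op{(f(x_i^Tx_j))_{i\in\mathcal I,j\in\mathcal J}}\le C\sqrt{np'}$.
\end{lemma}

\begin{proof}
For $E\subset\mathcal J$, let $X_E$ have rows $x_j^T$, $j\in E$. Let $\chi\ge1$ be the smallest number with $\op{X_E}^2\le\chi(p+\sqrt{n|E|})$ for all $E$. Since $\log\binom n\ell\le2\sqrt{n\ell}$, (\ref{eq:wish}) and a union bound give $\E\chi\le C$.

Condition on $(x_j)_{j\in\mathcal J}$. The map $F(x)=(f(x^Tx_j))_{j\in\mathcal J}$ is odd and Lipschitz. Almost everywhere, its Jacobian has norm $\beta(x)=\op{X_{E(x)}}$, where $E(x)=\{j:|x^Tx_j|>\sqrt n\}$. Since $n|E(x)|\le\|x\|^2\beta(x)^2$, we have $\beta(x)^2\le\chi(p+\|x\|\beta(x))$. Hence $\beta(x)\le\chi(\sqrt p+\|x\|)$.

The Maurey--Pisier inequality reduces the problem to the matrix with rows $DF(x_i)g_i$. Given the $x_i$, these rows are independent Gaussian vectors with covariance at most $\max_i\beta(x_i)^2I$. The expected norm of this matrix is therefore at most $2\sqrt n\max_i\beta(x_i)$. Finally, $\E\max_i\|x_i\|\le C\sqrt{p'}$.
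\end{proof}

Let $\cQ$ be the space of functions $x^TAx+b$. Its dimension is $d\le2p^2$. Write $\|f\|_{\Gamma,m}$ for the norm in $L^m(P_\Gamma)$.

\begin{lemma}\label{lem:poly}
The following hold for $\Gamma,\Gamma'\in\cC$.
\begin{enumerate}
\item[(a)] $\|q\|_{\Gamma,m}\le Cm\|q\|_{\Gamma,2}$ for $q\in\cQ$ and $m\ge2$.
\item[(b)] $\|\ip{a,T_\Gamma}\|_{\Gamma,2}\le C\|a\|$, and every $q\in\cQ$ equals $\ip{a,T_\Gamma}$ for some $a$ with $\|a\|\le C\|q\|_{\Gamma,2}$.
\item[(c)] $|(P_{\Gamma'}-P_\Gamma)f|\le2(1\wedge\fr{\Gamma'-\Gamma})\sup_{\Gamma''}\|f\|_{\Gamma'',2}$ for $f$ of polynomial growth, where $\Gamma''$ ranges over the segment from $\Gamma$ to $\Gamma'$.
\item[(d)] If $Y_1,\dots,Y_m$ are i.i.d.\ from $P_\Gamma$ and $m\ge p^2$, then $\E\sup_{\|q\|_{\Gamma,2}\le1}|\sum_i\varsigma_iq(Y_i)^2|\le Cp\sqrt m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Gaussian hypercontractivity. Part (b) follows from $P_\Gamma(\ip{A,xx^T-\Gamma}+b)^2=2\fr{\Gamma^{1/2}A\Gamma^{1/2}}^2+b^2$. For (c), the bound with factor $2$ is immediate. For the other bound, differentiate along the segment; the score has variance at most $2\fr{\Gamma'-\Gamma}^2$.

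For (d), a change of variables lets us take $\Gamma=I$ and $q(y)=\ip{A,H(y)}+b$ with $2\fr A^2+b^2\le1$. Let $y'$ be an independent copy of $y$. The vectors $u=(y+y')/\sqrt2$ and $v=(y-y')/\sqrt2$ are independent standard Gaussians, and direct expansion gives
$$q(y)^2=4\E\big[\tr(AH(u)AH(v))\mid y\big]+\ip{4A^2+2bA,H(y)}+P_Iq^2.$$
The last two terms contribute at most $C\E\fr{\sum_i\varsigma_iH(y_i)}+\sqrt m\le Cp\sqrt m$. By Jensen's inequality, the first contributes at most $4\E\op{\sum_i\varsigma_iH(u_i)\otimes H(v_i)}$. Apply Lemma \ref{lem:tensor} with $b_i=\varsigma_iH(u_i)$ and moment order $O(p)$. We have $\E b_*\le C(p+\log m)\le C\sqrt m$. Also $H(u)^2\preceq2p\,uu^T+((\|u\|^2-p)^2+1)I$, so $\E\sigma^2\le Cmp$. The resulting bound is $Cp\sqrt m$.
\end{proof}

The last lemma uses only parts (a) and (d), which hold for every $\Sigma\succ0$ by a change of variables. Its statement is also invariant under linear changes of coordinates. We may therefore use it in coordinates chosen from the data.

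\begin{lemma}\label{lem:unif}
Assume $\eta\le1/2$. Let $P=P_\Sigma$, and let $\hat P$ be the empirical distribution of $m\in[n/2,n]$ independent draws from $P$. Let $\cS$ be the set of sums $s$ of squares of elements of $\cQ$ with $Ps\le a_0:=\be/\eta$. Fix a $1/2$-net $\mathcal N$ of $\{q\in\cQ:Pq^2=1\}$ of size at most $5^d$. With probability at least $1-Ce^{-t}$, all $s\in\cS$ satisfy
\begin{enumerate}
\item[(i)] $|(\hat P-P)e^{-s}|\le C\be$;
\item[(ii)] $|(\hat P-P)(e^{-s}q)|\le C\eta\|q\|_{\Sigma,2}$ for all $q\in\cQ$, and $|(\hat P-P)(e^{-s}(v^Tx)^2)|\le Cr\,v^T\Sigma v$ for all $v$;
\item[(iii)] $(P-\hat P)(e^{-s}q^2)\le C\eta$ for all $q\in\mathcal N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $t=nr^2$, $p\le t\le n\eta^2$, $t\le n\be$ and $d\le2n\eta^2$. Let $\phi$ be the vector formed by an orthonormal basis of $\cQ$ in $L^2(P)$. Each $s\in\cS$ equals $\phi^TM\phi$ with $M\succeq0$ and $\tr M\le a_0$.

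(i) The map $s\mapsto1-e^{-s}$ is a contraction on $[0,\infty)$, and $s/a_0$ is a convex combination of functions $q^2$ with $Pq^2\le1$. By Lemma \ref{lem:poly}(d), the expected supremum is at most $Ca_0p/\sqrt n\le C\be$. Since $P(1-e^{-s})^2\le Ps^2\le Ca_0^2$, Talagrand's inequality adds $C(a_0\sqrt{t/n}+t/n)\le C\be$.

We next show that every fixed function $g$ satisfies
\begin{equation}\label{eq:mult}
\E\sup_{s\in\cS}|(\hat P-P)(e^{-s}g)|\le C\|g\|_{\Sigma,4}\sqrt{(1+a_0d)/n}\le C\|g\|_{\Sigma,4}\,r.
\end{equation}
It suffices to treat $(1-e^{-s})g$. For $g_i=g(Y_i)\ne0$, the map $z\mapsto g_i(1-e^{-z^2/g_i^2})$ is a contraction vanishing at zero. After symmetrization, it therefore suffices to bound $\E\sup_s|\sum_i\varsigma_i|g_i|\sqrt{s(Y_i)}|$. Now $\sqrt s=\sqrt{\pi/2}\,\E_\xi|\xi^T\phi|$ for $\xi\sim N(0,M)$, and $\E\|\xi\|\le\sqrt{a_0}$. A second contraction gives the bound $C\sqrt{a_0}\,\E\|\sum_i\varsigma_ig_i\phi(Y_i)\|\le C\|g\|_{\Sigma,4}\sqrt{a_0md}$. This proves (\ref{eq:mult}).

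(ii) Fix $q$ with $Pq^2\le1$. The Doob martingale increments of $\sup_s|(\hat P-P)(e^{-s}q)|$ are bounded by $(|q(Y_i)|+P|q|)/m$, and $q$ is subexponential by Lemma \ref{lem:poly}(a). By Bernstein's inequality for martingales and (\ref{eq:mult}), the supremum is at most $C(r+\sqrt{u/n}+u/n)$ with probability $1-e^{-u}$. A union bound over $\mathcal N$ with $u=t+d\log5$ proves the first claim. A union bound over a $1/4$-net of $\{v:v^T\Sigma v=1\}$ with $u=t+p\log9$ proves the second.

(iii) Take $g=q^2\wedge\eta^{-1}$, so that $P(q^2-g)\le\eta Pq^4\le C\eta$. By (\ref{eq:mult}) and Talagrand's inequality with $u=t+d\log5\le Cn\eta^2$, we have $\sup_s|(\hat P-P)(e^{-s}g)|\le C\eta$ for all $q\in\mathcal N$. The claim follows because $q^2\ge g$.
\end{proof}

\subsection{Analysis of the Filter}

\begin{proof}[Proof of Theorem \ref{thm:cert}]
All maxima over $Z$ are taken over $Z\in\cK_k$ with $\tr Z_{00}\le1$. Let $\Phi=\max_Z\sum_iy_i^TZ_{ii}y_i$ and $\mu=\E\Phi$. With $u,v$ as in the proof of Lemma \ref{lem:poly}, we have $H(y)=2\E[uv^T\mid y]$. Since $\sum_i\tr Z_{ii}\le k$, Jensen's inequality gives
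$$\mu\le k+2\E\max_Z\sum_ix_i^TZ_{0i}y_i,$$
where $(x_i)$ is an independent copy of $(y_i)$. Factor $Z_{ij}=W_i^TW_j$, so that $\fr{W_0}\le1$, and put $G_{ij}=x_i^Tx_j$. Then
$$\Big(\sum_ix_i^TZ_{0i}y_i\Big)^2=\Big\langle W_0,\sum_iW_iy_ix_i^T\Big\rangle^2\le\sum_{i,j}G_{ij}\,y_i^TZ_{ij}y_j.$$
The terms with $i=j$ sum to at most $\max_i\|x_i\|^2\Phi$, which has expectation at most $Cp'\mu$. The other terms sum to four times the average, over all partitions $\{1,\dots,n\}=\mathcal I\cup\mathcal J$, of the sum over $\mathcal I\times\mathcal J$. Fix a partition. For an $\mathcal I\times\mathcal J$ matrix $B$, define
$$\Lambda(B)=\max_Z\sum_{i\in\mathcal I,j\in\mathcal J}B_{ij}\,y_i^TZ_{ij}y_j.$$
We bound $\Lambda$ in two ways. Since $y_i^TZ_{ij}y_j=\ip{W_iy_i,W_jy_j}$,
\begin{equation}\label{eq:L1}
\Lambda(B)\le\op B\,\Phi.
\end{equation}
The second bound re-flattens the tensor, as in certificates for tensor PCA \cite{hss}. Because $Z_{ij}$ is symmetric, the sum defining $\Lambda(B)$ equals $\ip{Z_{\mathcal{IJ}},\mathcal A}$, where $\mathcal A$ has blocks $B_{ij}y_jy_i^T$. The nuclear norm of $Z_{\mathcal{IJ}}$ is at most $\sum_i\tr Z_{ii}\le k$, so $\Lambda(B)\le k\op{\mathcal A}$. Moreover,
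$$\mathcal A^T\mathcal A=\sum_{i\in\mathcal I}b_i\otimes y_iy_i^T,\qquad b_i=(B_{ij}B_{il}\,y_j^Ty_l)_{j,l\in\mathcal J}\succeq0.$$
Both $b_i$ and $\sum_ib_i$ are Gram matrices, which shows that
$$\op{b_i}=\Big\|\sum_jB_{ij}^2y_jy_j^T\Big\|_{\rm op},\qquad\Big\|\sum_ib_i\Big\|_{\rm op}=\Big\|\sum_jB_{\cdot j}B_{\cdot j}^T\otimes y_jy_j^T\Big\|_{\rm op}.$$
Apply Lemma \ref{lem:tensor} with $m\asymp\log(2n)$, first conditionally on $(y_j)_{j\in\mathcal J}$ and then to these two expressions. Taking the maximum over $i$ costs a factor $n^{1/m}\le C$. For fixed $B$ we obtain
\begin{equation}\label{eq:L2}
\E\Lambda(B)\le Ck\Big(\op B+\sqrt{p'}\max_i\|B_{i\cdot}\|+\sqrt{p'}\max_j\|B_{\cdot j}\|+p'\max_{i,j}|B_{ij}|\Big).
\end{equation}

Now let $B$ be $G=(G_{ij})_{\mathcal I\times\mathcal J}$ with its entries clipped to $[-\sqrt n,\sqrt n]$. It is independent of $(y_i)$. Lemma \ref{lem:soft} gives $\E\op{G-B}\le C\sqrt{np'}$, and hence $\E\op B\le Cn$. The largest row or column norm of $B$ is at most that of $G$, whose expectation is at most $C\sqrt{np'}$. Use (\ref{eq:L1}) for $G-B$ and (\ref{eq:L2}) for $B$ to get
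$$\mu\le k+C\big(\sqrt{np'}\,\mu+k(n+p'\sqrt n)\big)^{1/2}.$$
Since $\log n\le\sqrt n\le k\le n$, this yields $\mu\le C\sqrt{k(n+p\sqrt n)}$. Finally, $\op{Z_{ii}}\le1$ makes $\sqrt\Phi$ a $1$-Lipschitz function of $(y_i)$. Thus $\Phi\le2\mu+4k$ with probability at least $1-e^{-k}$.
\end{proof}

\begin{lemma}\label{lem:filter}
Let $\tau\le1/50$, and suppose $X_i=Y_i$ outside a set $\cB$ with $|\cB|\le k$. Assume that
$$(1-\tau)\Sigma\preceq\frac1n\sum_iY_iY_i^T\preceq(1+\tau)\Sigma,\qquad\frac1n\sum_iY_i^TZ_{ii}Y_i\le\tau\ip{Z_{00},\Sigma}\quad\text{for all }Z\in\cK_k.$$
Then Stage 1 ends with $(1-3\tau)\Sigma\preceq S\preceq(1+8\tau)\Sigma$.
\end{lemma}

\begin{proof}
By convexity, the second assumption gives $n^{-1}\sum_i\pi_iY_iY_i^T\preceq\tau\Sigma$ whenever $\pi\in[0,1]^n$ and $\sum_i\pi_i\le k$. We show by induction that $\sum_{i\notin\cB}(1-w_i)\le\sum_{i\in\cB}(1-w_i)$. This inequality implies $S\succeq(1-3\tau)\Sigma$, so every feasible $Z$ has $\ip{Z_{00},\Sigma}\le2$. The indices outside $\cB$ then contribute at most $2\tau$ to the objective. If the value exceeds $4\tau$, the indices in $\cB$ contribute more, and so they lose more weight. This completes the induction.

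At termination the optimum is at most $5\tau$. Taking $Z=(\pi_i\pi_jvv^T)$ with $\pi$ the indicator of $\cB$ gives $n^{-1}\sum_{i\in\cB}w_iX_iX_i^T\preceq5\tau S$. Hence $S\preceq(1+\tau)\Sigma+5\tau S$, which gives the upper bound.
\end{proof}

\subsection{Proofs of the Upper Bounds in Section \ref{sec:main}}

The upper bounds follow from one master theorem.

\begin{thm}\label{thm:master}
Let $k$ be admissible, and fix $\cB$ with $|\cB|\le k$. Suppose that $X_i$, $i\notin\cB$, are i.i.d.\ from $P_\Sigma$. The other observations are arbitrary and may depend on these. With probability at least $1-Ce^{-t}$, we have $d_{\rm op}(\hat\Sigma_k,\Sigma)\le C_*r$ and, if $\eta\le1/K'$, also $d_{\rm F}(\hat\Sigma_k,\Sigma)\le C_*\eta$.
\end{thm}

\begin{proof}
Complete the inliers to an i.i.d.\ sample $Y_1,\dots,Y_n$. For large $C_0$, Theorem \ref{thm:cert} and (\ref{eq:wish}) verify the assumptions of Lemma \ref{lem:filter} with probability $1-3e^{-k}$. Here $\tau^2\le C(\be+r^2)$ is small by admissibility. If $\eta>1/K'$, then $\be\le K'r^2$, so $\tau\le Cr$ and we are done.

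Suppose $\eta\le1/K'$, and work in the coordinates of Stage 2. Then $\op{\Sigma-I}\le1/4$. With probability $1-Ce^{-t}$, no inlier is set to zero, all simulated integrals are accurate, and Lemma \ref{lem:unif} holds for the empirical distribution $\hat P$ of the inliers. Write
$$\Pn=(1-\beta)\hat P+\nu,$$
where $\nu$ is a \emph{nonnegative} measure of mass $\beta\le\be$. Consider a round that starts with $\Gamma\in\cC$ and $\fr{\Gamma-\Sigma}\le\rho$, as the first round does. Put $L=1+\rho\le3\sqrt p$. Until the last paragraph, constants do not depend on $K'$.

\emph{Step 1: changing the model.} Write $s=h\sum_l\ip{a_l,T_\Gamma}^2$, and let $\gamma$ be $h$ times the number of terms. Let $w=e^{-s}$ and $q=\ip{a,T_\Gamma}$ with $\|a\|\le1$. For $\Gamma''$ between $\Gamma$ and $\Sigma$, the difference $T_\Gamma-T_{\Gamma''}$ is a constant of norm at most $\rho$. Lemma \ref{lem:poly}(a,b) therefore gives $\|q\|_{\Gamma'',8}\le CL$ and $\|s\|_{\Gamma'',4}\le C\gamma L^2$. Using $1-w\le s$ and $1\wedge\rho\le2\rho/L$ in Lemma \ref{lem:poly}(c), we get
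\begin{equation}\label{eq:shift}
\begin{gathered}
|(P-P_\Gamma)(1-w)|\le C\gamma\rho L,\qquad|(P-P_\Gamma)(wq^2)|\le C\rho L,\\
|(P-P_\Gamma)((1-w)q)|\le C\gamma\rho L^2.
\end{gathered}
\end{equation}

\emph{Step 2: the loop stops early.} Let $F(s)=(\Pn-P_\Gamma)(1-e^{-s})$. Each selected $q$ has $(\Pn-P_\Gamma)(wq^2)\ge2\lambda-\be\ge\lambda$, and $|q(X_i)|\le2n$. Since $z-z^2/2\le1-e^{-z}\le z$ for $z\ge0$,
$$F(s+hq^2)-F(s)\ge h\lambda-8h^2n^4\ge h\lambda/2.$$
Thus $F(s)\ge\gamma\lambda/2$ at all times. As long as $s\in\cS$, Lemma \ref{lem:unif}(i) and (\ref{eq:shift}) give $F(s)\le C\be+C\gamma\rho L$. Recall that $\lambda=K\rho L$. For large $K$, these two bounds imply
\begin{equation}\label{eq:time}
\gamma\le\frac{C\be}{K\rho L},\qquad Ps\le C\gamma L^2\le\frac{C\be}{K\eta}\le\frac{a_0}2,
\end{equation}
where we used $\rho/L\ge\eta/2$. One more iteration raises $Ps$ by at most $ChL^2\le a_0/2$, because $a_0\ge n^{-1/2}$. By induction, $s\in\cS$ and (\ref{eq:time}) hold throughout. In particular, the loop stops within $n^5$ iterations. From now on $K$ is fixed and $w$ is the final weight.

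\emph{Step 3: the weighted outliers.} At termination, $(\Pn-P_\Gamma)(w\ip{a,T_\Gamma}^2)\le3\lambda\|a\|^2$ for all $a$. We claim that
\begin{equation}\label{eq:out}
\nu\big(w\ip{a,T_\Gamma}^2\big)\le C\rho L\qquad\text{for }\|a\|\le1.
\end{equation}
If $\rho\ge1$, this follows from $\nu\le\Pn$ and Lemma \ref{lem:poly}(b). If $\rho<1$, that lemma shows that each $q\in\mathcal N$ equals $\ip{a,T_\Gamma}$ with $\|a\|\le C$. Then (\ref{eq:shift}) and Lemma \ref{lem:unif}(iii) give
$$\nu(wq^2)=(\Pn-P_\Gamma)(wq^2)+(P_\Gamma-P)(wq^2)+\beta P(wq^2)+(1-\beta)(P-\hat P)(wq^2)\le C\rho.$$
Since $q\mapsto\nu(wq^2)^{1/2}$ is a seminorm, the bound extends from $\mathcal N$ to the whole unit sphere of $\cQ$. This proves (\ref{eq:out}).

\emph{Step 4: the update.} For symmetric $A$ with $\fr A\le1$, let $q_A=\ip{A,xx^T-\Gamma}$. We have
\begin{equation}\label{eq:mean}
(P-P_\Gamma)q_A=\ip{A,\Sigma-\Gamma}.
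\end{equation}
Consequently, up to a simulation error of at most $\be$,
$$\ip{A,\Gamma^+-\Sigma}=\nu(wq_A)-\beta P(wq_A)-(P-P_\Gamma)((1-w)q_A)+(1-\beta)(\hat P-P)(wq_A).$$
The first term is at most $C\sqrt{\be\rho L}$ in absolute value, by Cauchy--Schwarz and (\ref{eq:out}). The second is at most $C\be L$, and so is the third, by (\ref{eq:shift}) and (\ref{eq:time}). Hence
\begin{equation}\label{eq:upd}
|\ip{A,\Gamma^+-\Sigma}|\le C\sqrt{\be\rho L}+C\be L+|(\hat P-P)(wq_A)|.
\end{equation}
The last term is at most $C\eta L$ by Lemma \ref{lem:unif}(ii). Since $\rho\ge K'\eta$ and $\eta\le1/K'$, we have $\eta L\le2\rho/K'$. Therefore $\fr{\Gamma^+-\Sigma}\le C\rho/\sqrt{K'}\le\rho/4$ for large $K'$. Projection onto $\cC$ does not increase this distance, so the next round starts as required.

In the last round $\rho=K'\eta\le1$, which gives the Frobenius bound. For the operator norm, take $A=vv^T$ with $\|v\|=1$. Lemma \ref{lem:unif}(i,ii) bounds the last term of (\ref{eq:upd}) by $Cr$. The other two terms are at most $C\sqrt{\be\eta}+C\be\le Cr$.
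\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\ell=\log(1/\delta)+C$ for a large $C$. Let $k^*$ be the smallest number $2^j\lceil\sqrt n\rceil$, $j\ge0$, with $k^*\ge2n\epsilon+2\ell$ and $t_{k^*}\ge\ell$. By minimality, there are two possibilities. In the first, $k^*\le C(\sqrt n+n\epsilon+\ell)$. In the second, $k=k^*/2$ satisfies $t_k<\ell<k$, which forces $nr_k^2=t_k<\ell$. As $r_{2k}\le2r_k$, both cases give $r_{k^*}^2\le C\cR(p,\delta)$. In particular $k^*$ is admissible. If $p^2\le cn$, then all admissible values have $\eta\le1/K'$, and
$$\eta_{k^*}^2\le2r_{k^*}^2+2p^2/n\le C\big(p^2/n+\epsilon^2+\log(1/\delta)/n\big).$$

By a Chernoff bound, the number of outliers exceeds $k^*$ with probability at most $e^{-\ell}$. Condition on their index set. Since $t_{2k}\ge2t_k$, Theorem \ref{thm:master} holds for all admissible grid values $k\ge k^*$ together, with probability $1-Ce^{-\ell}$. On this event $k^*$ passes the selection rule, so $\hat k\le k^*$. The triangle inequality gives $d_{\rm op}(\hat\Sigma,\Sigma)\le3C_*r_{k^*}$ and, when $p^2\le cn$, also $d_{\rm F}(\hat\Sigma,\Sigma)\le3C_*\eta_{k^*}$.
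\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:band}]
For (i), add independent $N(0,I)$ noise to the observations and estimate $\Sigma+I$ by Theorem \ref{thm:main}. Subtract $I$ and clip the eigenvalues to $[0,M]$. By Weyl's inequality, clipping at most doubles the error. The error is also always at most $M$, which covers the case $\cR(p,\delta)>c$.

For (ii), split the coordinates into consecutive blocks of length at most $m$, all but the last of length $m$. Apply (i) at level $\delta/p$ to each union of two adjacent blocks, or to the single block if $p\le m$. Assemble the results into a block tridiagonal matrix. Its distance from the block tridiagonal part of $\Sigma$ is at most three times the largest of the errors. The rest of $\Sigma$ has operator norm at most $\Delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ell}}

Let $m_u$ be the sample median of $(u^TX_i)^2$. For fixed $u$, Hoeffding's inequality and (\ref{eq:G}) give
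\begin{equation}\label{eq:med}
|m_u/u^T\Sigma u-1|\le C\sqrt\kappa\big(\epsilon+\sqrt{\log(1/\delta)/n}\big)
\end{equation}
with probability $1-c\delta$. Let $p_0$ be a large absolute constant. If $p<p_0$, minimize $\max_u|u^T\hat\Sigma u-m_u|$ over symmetric matrices, with $u$ in a fixed $1/4$-net of the sphere. This linear program has constant size, and (\ref{eq:med}) gives the result.

Let $p\ge p_0$. We construct an estimator that satisfies the operator norm conclusion of Theorem \ref{thm:master} up to a scalar multiple, for independent observations. This suffices. Dividing each estimate by its $(1,1)$ entry at most doubles its $d_{\rm op}$ error, now measured from $\Sigma/\Sigma_{11}$. We then choose $k$ by the $d_{\rm op}$ rule as before, multiply by $m_{e_1}$, and use (\ref{eq:med}).

Split the sample into three independent parts, and let $n$ now denote the size of a part. Only the spatial signs $z=\sqrt p\,X/\|X\|$ will be used, so we may take the inliers to be Gaussian. An observation equal to zero is assigned an arbitrary sign.

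\emph{First part: preconditioning.} We use \cite[Theorem 1.5]{dtk}. Given $m$ nonzero points, a randomized strongly polynomial algorithm returns, with high probability, one of two objects. The first is an invertible linear map after which the spatial signs satisfy $m^{-1}\sum_iz_iz_i^T\preceq2I$. The second is a proper subspace $W$ containing more than $m\dim(W)/p$ of the points. Both outputs can be verified, so repetition makes the failure probability at most $e^{-n}$.

Whenever a subspace is returned, delete its points and run the algorithm again. Almost surely, a proper subspace contains at most $\dim W$ inliers. So while $m\ge2p$, most of the deleted points are outliers. By induction, the process ends with a linear map and with a set $\mathcal G$ of at least $n-2k$ inliers.

Work in the new coordinates, and write the inliers as $\Sigma^{1/2}y_i$. With probability $1-Ce^{-cn}$, the completed Gaussian sample satisfies $\sum_{i\le n}y_iy_i^T\preceq2nI$ and $\sum_{i\le n}|v^Ty_i|\ge n/2$ for all unit $v$. These events are rotation invariant, so the choice of coordinates does not affect them. By Cauchy--Schwarz, $\sum_{\mathcal G}|v^Ty_i|\ge n/2-2\sqrt{kn}\ge n/4$. For a top eigenvector $v$ of $\Sigma$,
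$$\frac{2n}p\ge\op\Sigma\sum_{\mathcal G}\frac{(v^Ty_i)^2}{y_i^T\Sigma y_i}\ge\op\Sigma\frac{(\sum_{\mathcal G}|v^Ty_i|)^2}{\sum_{\mathcal G}y_i^T\Sigma y_i}\ge\frac{n\op\Sigma}{32\tr\Sigma}.$$
After normalizing $\tr\Sigma=p$, we have $\op\Sigma\le64$.

\emph{Second part: filtering.} An inlier sign is $z=\zeta x$, where $x\sim N(0,\Sigma)$ and $\zeta^{-2}=\|x\|^2/p$ has mean one and variance at most $C/p$. Put $Y=z\,\mathbb{I}\{\zeta^2\le2\}$. Then $Y\ne z$ with probability at most $C/p$. So with probability $1-e^{-k}$, the observed signs differ from a sample $(Y_i)$ in at most $k'=\lceil C(k+n/p)\rceil$ places.

We have $|\zeta^2\mathbb{I}\{\zeta^2\le2\}-1|\le2|\zeta^{-2}-1|$. By Cauchy--Schwarz, $\E YY^T$ is within relative operator norm error $C/\sqrt p$ of $\Sigma$. Since $|v^TY|\le\sqrt2|v^Tx|$, the sub-Gaussian version of (\ref{eq:wish}) \cite{versh} applies to $(Y_i)$. Also $Y_i^TZ_{ii}Y_i\le2x_i^TZ_{ii}x_i$, so Theorem \ref{thm:cert} applies. Thus Lemma \ref{lem:filter} holds with $k'$ and $\tau'=C\sqrt{\tau^2+1/p}$ in place of $k$ and $\tau$, with probability $1-Ce^{-k}$. The number $\tau'$ is small for large $p_0$. If $\eta>1/K'$, then $1/p\le C\be$ and $\tau'\le Cr$, and we return the output of the filter.

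\emph{Third part: reweighting.} Otherwise, whiten by the output of the filter and normalize $\tr\Sigma=p$ again, so that $\Sigma\in\cC$. Run Stage 2 on the spatial signs of the third part. Replace $\cC$ by $\{\Gamma\in\cC:\tr\Gamma=p\}$, and let $P_\Gamma$ now be the law of the sign $z$ of $x\sim N(0,\Gamma)$. The analysis of Stage 2 used only Lemma \ref{lem:poly} and (\ref{eq:mean}), so we check these.

On the sphere, every $q\in\cQ$ has the form $z^TAz$. Write $x=\Gamma^{1/2}y$. The ratio $\omega=\|y\|^2/\|x\|^2\in[1/2,2]$ is a function of $z$, and $\|y\|$ is independent of $z$. Hence
$$z^TAz=\omega\,\E[x^TAx\mid z],\qquad(z^TAz)^2=\frac p{p+2}\,\omega^2\,\E[(x^TAx)^2\mid z].$$
Parts (a) and (d) of Lemma \ref{lem:poly} follow from their Gaussian versions by Jensen's inequality and contraction. These identities also give $\|z^TAz\|_{\Gamma,2}\asymp\fr A+|\ip{A,\Gamma}|$. Moreover, $\ip{A,zz^T-\Gamma}=z^TA^\circ z$ for $A^\circ=A-\ip{A,\Gamma}I/p$, which satisfies $\ip{A^\circ,\Gamma}=0$ and $\fr{A^\circ}\le3\fr A$. Together these facts give (b). Part (c) is inherited, because $z$ is a function of $x$.

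It remains to replace (\ref{eq:mean}). Differentiate $\E[z^TAz-x^TAx]$ along the segment from $\Gamma$ to $\Sigma$. The derivative at a point $\Gamma''$ is unchanged if a multiple of $I$ is added to $A$. So we may assume $\ip{A,\Gamma''}=0$ and $\fr A\le3$. The integrand is $(p/\|x\|^2-1)x^TAx$. For $p\ge20$, H\"older's inequality bounds its $L^2$ norm by $C/\sqrt p$. The score has $L^2$ norm at most $2\rho$. Thus (\ref{eq:mean}) holds up to an error $C\rho/\sqrt p$.

For large $p_0$, this error is at most $\rho/4$, so each round still halves $\rho$. In the last round, it is at most $CK'(\be+\sqrt{p/n})\le Cr$. This completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:low}}

Let $a_j$ be the mean of the $j$th orthonormal Hermite polynomial under the law of $v^TX$ given $v$. Under $N(0,1+b)$, the odd polynomials have mean zero, and the $2l$th has mean $b^l(2l-1)!!/\sqrt{(2l)!}$. Hence the odd $a_j$ vanish, $a_2=0$, and $|a_{2l}|\le2\epsilon(\theta/\epsilon)^l$. Define $c_m\ge0$ by
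$$g(x)=\Big(1+\sum_{l\ge2}a_{2l}^2x^l\Big)^n=1+\sum_{m\ge2}c_mx^m.$$
Given $v$, the Hermite coefficients of degree $j$ of one observation form the tensor $a_jv^{\otimes j}$. Expand $f$ in the Hermite basis and apply Cauchy--Schwarz. With $v'$ an independent copy of $v$, this gives
$$|\E_1f-\E_0f|^2\le{\rm Var}_0(f)\sum_{2\le m\le D/2}c_m\E(v^Tv')^{2m}.$$
We have $\E(v^Tv')^{2m}\le(2m-1)!!/p^m\le(m/p)^m$. Since $c_mx^m\le g(x)$, the $m$th term is at most $8^{-m}g(8m/p)$. The assumptions give
$$z:=\frac{\theta^2}{\epsilon^2}\cdot\frac{8m}p\le\frac m{4\epsilon\sqrt{nD}}\le\frac18.$$
Therefore $g(8m/p)\le\exp(8n\epsilon^2z^2)\le\exp(m^2/(2D))\le2^m$. The sum is at most $\sum_{m\ge2}4^{-m}=1/12$. \qed

\end{document}
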